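\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Yb}{\overline Y}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hF}{h_{\mathrm{Fal}}}

\begin{document}
\title{CM Points Meet Every Large Special Divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li proved that any two CM elliptic curves become $m$-isogenous modulo some prime. We prove the analogue, for large $m$, on orthogonal Shimura varieties of every dimension $n\ge3$. Each CM point, whatever its field and conductor, meets the special divisor of index $m$ in at least $m^c$ characteristics, with constants depending only on the Shimura variety. This comes from an asymptotic formula for the arithmetic intersection number that is uniform over all CM points. As an application, for every large $D$, every principally polarized CM abelian surface acquires real multiplication of discriminant $D$ modulo some prime.
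\end{abstract}
\maketitle

\section{Introduction}

Let $(L,Q)$ be a maximal quadratic lattice of signature $(n,2)$ with $n\ge3$, and let $\Mc$ be the integral model over $\Zb$ of its GSpin Shimura variety \cite[\S4]{AGHM}. The moduli of principally polarized abelian surfaces arise in this way, as do the period spaces of K3 surfaces of degree $2k$ with $k$ squarefree. On $\Mc$ there is a line bundle $\omega$ of modular forms of weight one, with its Petersson metric. For $\mu\in L^\vee/L$ and positive $m\in Q(\mu)+\Zb$ there is a special divisor $\Zc(m,\mu)$, whose complex points are the periods orthogonal to a vector $\lambda\in\mu+L$ with $Q(\lambda)=m$. Put $\kappa=1+n/2$, and write the Eisenstein series of weight $\kappa$ attached to $L$ as
$$
\mathfrak e_0-\sum_{m,\mu}w(m,\mu)\,q^m\mathfrak e_\mu .
$$
Since each $L\otimes\Zb_p$ splits off a hyperbolic plane, the local densities are bounded below, and $w(m,\mu)\asymp m^{n/2}$.

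For the lattice $M_2(\Zb)$ of signature $(2,2)$, the corresponding objects are the square of the $j$-line and the zero loci of the modular polynomials $\varphi_m$. After work of Habegger \cite{Hab} and Bilu--Habegger--K\"uhne \cite{BHK}, Li \cite{Li} showed that no value of $\varphi_m$ at a pair of singular moduli is a unit. In other words, every CM point meets every special divisor in some positive characteristic. Our aim is a statement in higher dimension which, like Li's, allows no exceptional CM point.

A CM point $x$ has potentially good reduction, so it extends to a point of $\Mc(\Oc_k)$ for some number field $k$. Put
$$
h(x)=\frac{\widehat{\deg}\,x^*\omega}{[k:\Qb]},\qquad h^+(x)=\max(1,h(x)).
$$
The function $h$ is bounded below. If the generic point of $x$ is not on $\Zc(m,\mu)$, define
$$
i_p(x;m,\mu)=\frac1{[k:\Qb]}\sum_{\mathfrak p\mid p}\bigl(x\cdot\Zc(m,\mu)\bigr)_{\mathfrak p}\log \mathrm{Nm}\,\mathfrak p .
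$$
Up to normalization, $\sum_p i_p$ is the analogue of the logarithm of the norm factored by Gross and Zagier \cite{GZ}.

\begin{thm}\label{thm:main}
Let $m\ge2$, and let $x$ be any CM point not on $\Zc(m,\mu)$.
\begin{enumerate}
\item As $m\to\infty$,
$$
\sum_p i_p(x;m,\mu)=(1+o(1))\,w(m,\mu)\Bigl(h(x)+\tfrac12\log m\Bigr),
$$
where the term $o(1)$ is uniform in $x$ and $\mu$.
\item There are $C,\delta>0$, depending only on $L$, such that for every prime $p$
$$
i_p(x;m,\mu)\le C\,m^{n/2}\Bigl(\frac{\log p}{p}+\frac{h^+(x)+\log m}{m^{\delta}}\Bigr).
$$
\end{enumerate}
\end{thm}

\begin{rmk}
There is no condition on the CM field, on its degree, or on the order acting at $x$, and no relation between $m$ and the discriminant of $x$ is assumed. The proof uses neither a zero-free region nor equidistribution of CM points.
\end{rmk}

Comparing the two parts of the theorem gives the following.

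\begin{cor}\label{cor:primes}
There are $m_0,c>0$, depending only on $L$, such that for $m\ge m_0$ every CM point of $\Mc$ meets $\Zc(m,\mu)$ in at least $m^c$ distinct positive characteristics.
\end{cor}

\begin{rmk}
For a single CM point, one could obtain such a result from its small primes of supersingular reduction. The point is that $m_0$ and $c$ are the same for all CM points, including those which are ordinary at every small prime. The exponent $c$ cannot exceed $1$ (Remark \ref{rmk:sharp}).
\end{rmk}

In terms of units, the corollary reads as follows. It applies to every Borcherds product whose input has a non-negative principal part with a non-zero coefficient at $(-m,\mu)$.

\begin{cor}\label{cor:unit}
Let $m\ge m_0$, and let $S$ be a set of fewer than $m^c$ primes. If a section of a power of $\omega$ on $\Mc$ vanishes along $\Zc(m,\mu)$, then none of its CM values is an $S$-unit. That is, at no CM point does it generate the line bundle outside $S$.
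\end{cor}

Li expressed the hope of treating genus $2$. The counterpart of his result on isogenies is the next statement.

\begin{cor}\label{cor:surfaces}
There are absolute constants $D_0,c>0$ with the following property. Let $\Oc_D$ be a quadratic order of discriminant $D\ge D_0$, and let $A$ be any principally polarized CM abelian surface over $\overline\Qb$. Then, for at least $D^c$ primes $p$, some reduction of $A$ in characteristic $p$ carries an action of $\Oc_D$ by Rosati-symmetric endomorphisms.
\end{cor}

\begin{rmk}
Some restriction on $m$ is necessary. The curve $y^2+y=x^5$ has CM and potentially good reduction everywhere \cite{BMM}, so Corollary \ref{cor:surfaces} fails for $D=1$. We do not compute $m_0$, and we prove nothing about the finitely many divisors with $m<m_0$. In particular, the questions of Habegger and Pazuki \cite{HP} on bad reduction in genus $2$, which concern $D=1$, are not addressed here.
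\end{rmk}

Exact formulas for these intersection numbers, or for CM values of Borcherds products, are known in many cases \cite{Sch,BKY,AGHM}. They are sums of non-negative terms, and it is not visible from them that some term is non-zero. Li overcame this with a higher Green's function, using the absence of cusp forms of level one in small weight. That input is not available for a general $L$. Herrero, Menares and Rivera-Letelier \cite{HMR} proved finiteness for $S$-units on the $j$-line. For one fixed point, not necessarily CM, Charles \cite{Cha} and Shankar--Shankar--Tang--Tayou \cite{SSTT} showed that the special divisors taken together are met at infinitely many primes. Jiang and Shankar \cite{JS} have an $S$-integrality theorem for a fixed ordinary curve in characteristic $p$.

We follow the Arakelov-theoretic outline of \cite{Cha,SSTT}: compute the height of $x$ with respect to $\Zc(m,\mu)$ by modularity, and then estimate each local term. Uniformity in $x$ requires two further inputs. First, a conjugate of $x$ may lie deep in a cusp, so the Green's function must be estimated on the whole variety. We do this in Section \ref{sec:green} by potential theory on a toroidal compactification. Second, a conjugate may lie very near the divisor. As in \cite{HP}, Liouville's inequality bounds the distance in terms of the discriminant of $x$. In Section \ref{sec:cm} we bound the logarithm of this discriminant, conductor included, by a multiple of $h^+(x)$. At a given place, each branch of $\Zc(m,\mu)$ therefore contributes $O(h^+(x)+\log m)$. Only $o(m^{n/2})$ branches can be close to one point, so no place carries much of the height.

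Implied constants depend only on $L$, on choices made once and for all, and on any parameters shown in subscripts.

\section{Borcherds Products and Green's Functions}\label{sec:green}

We abbreviate $w=w(m,\mu)$ and $\Zc=\Zc(m,\mu)$. Rational powers of line bundles and of their sections are understood after clearing denominators. Means over $\Mc(\Cb)$, which is connected, are taken with respect to the invariant probability measure.

\begin{prop}\label{prop:borcherds}
There are fixed special divisors $\Zc_1,\dots,\Zc_t$ with the following property. For each $(m,\mu)$ there are rational numbers $a_i=O(m^{\kappa/2})$ and $w'=w+O(m^{\kappa/2})$, and a rational section $\psi$ of $\omega^{w'}$ on $\Mc$, such that
$$
\operatorname{div}\psi=\Zc-\sum_i a_i\Zc_i,\qquad
\int_{\Mc(\Cb)}\log\|\psi\|=\tfrac12w\log m+O(m^{n/2}).
$$
\end{prop}

\begin{proof}
The cusp forms of weight $\kappa$ for the Weil representation have a basis with rational coefficients \cite{McG}. Choose indices $(m_i,\mu_i)$ whose coefficient functionals form a basis of the dual space, and put $\Zc_i=\Zc(m_i,\mu_i)$. Let the $a_i$ be the coordinates of the functional at $(m,\mu)$. Hecke's bound gives $a_i=O(m^{\kappa/2})$. By \cite[Theorem 3.1]{Bor}, there is a weakly holomorphic form of weight $2-\kappa$ whose principal part is the symmetrization of $q^{-m}\mathfrak e_\mu-\sum a_iq^{-m_i}\mathfrak e_{\mu_i}$. Pairing it with the Eisenstein series shows that its constant term is $w'=w-\sum a_iw(m_i,\mu_i)$. By \cite[Theorem A]{HM}, its Borcherds product $\psi$ has the stated weight and the stated divisor on the integral model, and $-2\log\|\psi\|$ is its regularized theta lift.

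Kudla's theorem \cite{Kud} (see also \cite{BK}) expresses the mean of this lift as the pairing of the input form with the limits, as $v=\operatorname{Im}\tau\to\infty$, of the coefficients of the derivative at $s=0$ of $\sum_\gamma(v^s\mathfrak e_0)|_\kappa\gamma$. The constant term contributes $O(|w'|)$. The limiting coefficient of this series at $(m,\mu)$ is the product of $m^{\kappa-1+s}$, a gamma factor, and a Dirichlet series. The last converges absolutely near $s=0$, uniformly in $m$, because $\kappa>2$. The coefficient equals $-w$ at $s=0$, so its derivative is $-w\log m+O(m^{n/2})$. As $\kappa/2<n/2$, the result follows.
\end{proof}

Thus $\psi$ gives a section $\sigma$, with divisor exactly $\Zc$, of
$$
\Lc=\omega^{w'}\otimes\Oc\Bigl(\sum a_i\Zc_i\Bigr).
$$

Fix a cover $Y\to\Mc_\Qb$ of neat level and a smooth projective toroidal compactification $\Yb$ with boundary divisor $\partial$. Let $Z,Z_i$ be the pullbacks of $\Zc,\Zc_i$ to $Y$, with closures $\overline Z,\overline Z_i$. Fix smooth metrics on the bundles $\Oc(\overline Z_i)$. Together with the Petersson metric, they define $\|\sigma\|$ on $Y(\Cb)$. Let $b=-\log\|1_\partial\|\ge1$ be defined by a smooth metric on $\Oc(\partial)$. We use the following standard facts \cite{AMRT,Mum}.

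\begin{enumerate}
\item[(a)] The bundle $\omega$ extends to $\Yb$, and a power of it is the pullback of an ample bundle on the Baily--Borel compactification. The image of $\partial$ there has dimension at most $1\le n-2$. For some effective $\Qb$-divisor $B$ supported on $\partial$, the class $\omega-B$ is ample.
\item[(b)] The logarithm of the ratio of the Petersson metric to a smooth metric is $O(\log 2b)$. Its curvature $\Omega$ extends to a closed positive current in $c_1(\omega)$, and all Lelong numbers of this current vanish.
\item[(c)] The function $b$ is integrable for the invariant measure.
\end{enumerate}

For (c), consider a Siegel set along a one-dimensional cusp. It has coordinates $1\ll y_1\ll y_2$ in which $b\ll y_2$ and the measure is $\ll y_1^{-2}y_2^{-n}\,dy_1\,dy_2$, so the integral converges for $n\ge3$. If there is no such cusp, one has $b\ll y$ and measure $\ll y^{-n-1}dy$.

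\begin{lemma}\label{lem:currents}
As $m\to\infty$, the currents $w^{-1}[\overline Z]$ converge weakly to $\Omega$ on $\Yb(\Cb)$. Moreover, the order of $\sigma$ along each component of $\partial$ is $o(w)$.
\end{lemma}

\begin{proof}
We work on one connected component and fix an ample class $H$. Let $D\ne0$ be an effective real divisor supported on $\partial$, whose image in the Baily--Borel compactification has dimension $e$. Put $\alpha=\omega^eH^{n-2-e}$. Then
\begin{equation}\label{eq:negative}
D\cdot\omega\cdot\alpha=0,\qquad D^2\cdot\alpha<0.
\end{equation}
The first assertion follows from (a). A multiple of $\alpha$ is the class of a smooth surface on which $\omega^2>0$ and $D$ is effective and non-zero. So the second is the Hodge index theorem.

It follows that the components of $\partial$ are numerically independent. Indeed, a relation $D\equiv D'$ between effective divisors without common components would give $D^2\alpha=DD'\alpha\ge0$.

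Write $\operatorname{div}\sigma=\overline Z+D_m$ on $\Yb$, with $D_m$ supported on $\partial$. By Proposition \ref{prop:borcherds},
\begin{equation}\label{eq:class}
w^{-1}(\overline Z+D_m)\longrightarrow\omega\quad\text{numerically}.
\end{equation}
Since $D_m\cdot\omega^{n-1}=0$, we get $\overline Z\cdot\omega^{n-1}\sim w\,\omega^n\to\infty$. The components of $Z$ have multiplicity at most two, and they come from closed orbits of the maximal connected subgroup $\mathrm{SO}(n-1,2)^0$. By the theorems of Mozes--Shah and Clozel--Ullmo \cite{MS,CU}, these orbits equidistribute. In terms of currents \cite[\S2]{TT}, this says that $w^{-1}[Z]\to\Omega$ on the open variety $Y(\Cb)$.

It remains to exclude mass on the boundary. Put $W=\max(w,\overline Z\cdot H^{n-1})$. Along a subsequence, $w/W$ tends to some $a\ge0$ and $W^{-1}[\overline Z]$ converges. By the support theorem \cite[III.2]{Dem}, the limit is $a\Omega+[D]$ with $D\ge0$ supported on $\partial$. If $D\ne0$, then $\overline Z\cdot D\cdot\alpha\ge0$ gives $(a\omega+D)\cdot D\cdot\alpha\ge0$ in the limit, contrary to \eqref{eq:negative}. Hence $D=0$. If $a$ were $0$, the limit would be both zero and of $H$-degree one. So $a>0$, and the first claim follows. Now \eqref{eq:class} shows that $D_m/w\to0$ numerically, which gives the second.
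\end{proof}

Let $d(y,Z)$ be the distance from $y\in Y(\Cb)$ to $Z$ in the invariant metric, and put $\rho(y)=\log^+(1/d(y,Z))$.

\begin{prop}\label{prop:green}
For every $\epsilon>0$, all $m$ large in terms of $\epsilon$, and all $y\in Y(\Cb)\setminus Z$,
$$
\Bigl|\log\|\sigma(y)\|-\tfrac12w\log m\Bigr|\le\epsilon\,w\,\bigl(b(y)+\rho(y)+\log m\bigr).
$$
\end{prop}

\begin{proof}
Again we work on one component. Regard $\sigma$ as a section of $\Lc(-D_m)\cong\Oc(\overline Z)$ on $\Yb$. Give this bundle the metric $\|\cdot\|'$ built from fixed smooth metrics on $\omega$, on the $\Oc(\overline Z_i)$, and on the bundles of the boundary components. Put $u=w^{-1}\log\|\sigma\|'$. By (b) and Lemma \ref{lem:currents}, for large $m$ we have
\begin{equation}\label{eq:compare}
\bigl|u-w^{-1}\log\|\sigma\|\bigr|\le\epsilon b+O_\epsilon(1).
\end{equation}
Also $dd^cu=w^{-1}[\overline Z]-\theta_m$, where $\theta_m$ lies in a bounded subset of a finite-dimensional space of smooth closed forms. Hence, with $u^*=\sup u$, the functions $u-u^*$ are bounded in $L^1(\Yb)$.

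Fix a finite atlas and a Riemannian distance $\dist$ on $\Yb(\Cb)$. Let $\nu(y,r)$ be the mass of $w^{-1}[\overline Z]$ in the coordinate ball of radius $r$ about $y$, divided by $r^{2n-2}$. It increases with $r$ \cite[III.5]{Dem}. By (b) and Dini's lemma, the corresponding ratios for $\Omega$ tend to zero with $r$, uniformly in $y$. So Lemma \ref{lem:currents} and compactness give $r=r(\epsilon)$ such that $\nu(y,r)\le\epsilon$ for all $y$ and all large $m$. Jensen's formula and the $L^1$ bound now give
$$
0\le u^*-u(y)\le O_\epsilon(1)+O\Bigl(\int_0^r\nu(y,t)\frac{dt}t\Bigr)
\le O_\epsilon(1)+O\Bigl(\epsilon\log^+\frac1{\dist(y,\overline Z)}\Bigr).
$$

A coordinate ball about $y$ of radius $\gg e^{-b(y)}$ avoids $\partial$, so it lifts to the bounded symmetric domain. The Schwarz lemma then yields $\dist(y,\overline Z)\gg e^{-b(y)}\min(1,d(y,Z))$. Together with \eqref{eq:compare}, this shows
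\begin{equation}\label{eq:pointwise}
\bigl|w^{-1}\log\|\sigma\|-u^*\bigr|\le O_\epsilon(1)+O\bigl(\epsilon(b+\rho)\bigr).
\end{equation}

To determine $u^*$, we integrate \eqref{eq:pointwise}. By unfolding, the set $\{d(\cdot,Z)\le t\}$ has measure $O(wt^2)$ for $t\le1$. So $\rho$ has mean $O(\log m)$. By (c) and Proposition \ref{prop:borcherds},
$$
|u^*-\tfrac12\log m|\le O_\epsilon(1)+O(\epsilon\log m).
$$
Insert this into \eqref{eq:pointwise}, absorb $O_\epsilon(1)$ into $\epsilon\log m$, and rename $\epsilon$.
\end{proof}

Suppose now that $x\in\Mc(\Oc_k)$ and that its generic point lifts to $y\in Y(k)$. For a function $F$ on $Y(\Cb)$, write $\langle F\rangle$ for its average over the images of $y$ under all embeddings $k\to\Cb$.

\begin{lemma}\label{lem:weil}
We have $h(x)\ge-O(1)$ and $\langle b\rangle\ll h^+(x)$. Any fixed Weil height on $\Yb$ is $O(h^+(x))$ at $y$, and so is $\widehat{\deg}\,x^*\Oc(\Zc_i)/[k:\Qb]$.
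\end{lemma}

\begin{proof}
Consider a line bundle on $\Mc$ with an extension of its pullback to $\Yb$. Its integral structure agrees at almost all primes with one coming from a projective model of $\Yb$. At the other primes the two differ by a bounded amount on integral points of $\Mc$. So, for smooth metrics on $\Yb$, normalized arithmetic degrees are Weil heights up to $O(1)$. By (b) and concavity, $h_\omega(y)=h(x)+O(\log2\langle b\rangle)$. By (a),
$$
\langle b\rangle\le h_\partial(y)+O(1)\le C\,h_{\omega-B}(y)+O(1)\le C\,h_\omega(y)+O(1)
$$
for a constant $C$. These two estimates give the first two claims, and also $h_{\omega-B}(y)\ll h^+(x)$. The rest follows because $\omega-B$ is ample.
\end{proof}

\section{Heights and Special Endomorphisms of CM Points}\label{sec:cm}

Embed $L$ primitively in an even unimodular lattice $L^\diamond$ of signature $(n^\diamond,2)$, and let $\Lambda$ be its orthogonal complement. Let $A\to\Mc$ be the pullback of the Kuga--Satake abelian scheme of $L^\diamond$, and let $g$ be its relative dimension.

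We recall the following from \cite[\S\S4.3--4.5]{AGHM} and \cite[\S6]{HM}. A connected $\Mc$-scheme $S$ has a lattice $V(S)\subset\End(A_S)$ of special endomorphisms. It contains $\Lambda$, and the form $Q(\phi)=\phi\circ\phi$ is integral and positive definite on it. The $\ell$-adic realization embeds $V(S)$ isometrically in $L^\diamond\otimes\Zb_\ell$. The de Rham realization preserves the bilinear form and takes values in a locally free module $\mathrm{Fil}^0$ of rank $n^\diamond+1$. For each $\mu$, fix $\nu\in\Lambda^\vee$ with $\mu+L+\nu\subset L^\diamond$. Then the lifts of $S$ to $\Zc(m,\mu)$ are the elements of
\begin{equation}\label{eq:moduli}
\{\phi\in V(S):\ \phi-\nu\perp\Lambda,\ \ Q(\phi-\nu)=m\}.
\end{equation}

\subsection{CM points}

Let $x$ be a CM point over $\overline\Qb\subset\Cb$. It gives a negative plane $z$ in $V^\diamond_{\mathbb R}$, where $V^\diamond=L^\diamond\otimes\Qb$, and a lattice $L_x^\diamond$ in the genus of $L^\diamond$. The homology $\mathbf H=H_1(A_x,\Zb)$ is the Clifford algebra of $L^\diamond_x$. The space $V^\diamond$ acts on $\mathbf H_\Qb$ by left multiplication, and $L^\diamond_x=V^\diamond\cap\End(\mathbf H)$.

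Let $T$ be the smallest rational subspace with $z\subset T_{\mathbb R}$, and put $N=T^\perp$. Then $V(x)=N\cap L_x^\diamond$. By \cite{Zar}, $T$ is a Hermitian line over a CM field $E$. Let $F$ be the maximal real subfield of $E$, put $d=[F:\Qb]$, and let $K\subset\Cb$ be the Galois closure of $E$. All these degrees are bounded in terms of $n$.

For the embeddings $\tau:E\to K$, choose eigenvectors $e_\tau\in T_K$ with $(e_\tau,e_{\bar\tau})=1$. In the Clifford algebra put $\pi_\tau=e_\tau e_{\bar\tau}$. These are commuting idempotents with $\pi_\tau+\pi_{\bar\tau}=1$, and the Galois group permutes them as it permutes the $\tau$. The products $\prod_{\tau\in\Phi}\pi_\tau$, over the $2^d$ CM types $\Phi$, are orthogonal idempotents of equal rank. They span $E^\sharp\otimes K$, where $E^\sharp\subset\End^0(A_x)$ is the total reflex algebra of \cite{AGHM}. For one embedding $\tau_0$, belonging to the plane $z$, the idempotent $\pi=\pi_{\tau_0}$ acts as the identity on $\operatorname{Lie}A_x$ and kills the Hodge filtration of $H_1^{\mathrm{dR}}(A_x)$.

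The $\tau$-component of $\phi\in V^\diamond$ is $\phi_\tau=\pi_\tau\phi\pi_{\bar\tau}$. Therefore
\begin{equation}\label{eq:q}
q_\tau(\phi):=g^{-1}\Tr(\pi_\tau\phi\pi_{\bar\tau}\phi)=Q(\phi_\tau+\phi_{\bar\tau}).
\end{equation}

Let $f=f(x)$ be the least positive integer such that $f\pi\in\End(A_x)\otimes\Oc_K$. Then every $f\pi_\tau$ is integral, and all Galois conjugates of $x$ have the same $f$. This integer will play the role of the discriminant of $x$.

\subsection{A lower bound for the height}

\begin{prop}\label{prop:height}
For every CM point $x$ we have $\log f(x)\ll h^+(x)$.
\end{prop}

We compare the stable Faltings height $\hF$ with a naive height by means of the Hodge--Tate map. This is close in spirit to the intrinsic norms of \cite{PST}. Step 1 is Colmez's argument from \cite{Col98}, and Step 3 is a lattice version of the parallelogram inequality of \cite{Rem}.

\begin{proof}
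Put $W=\pi\mathbf H_K$ and $\overline W=(1-\pi)\mathbf H_K$. For a lattice $X\subset\mathbf H_\Qb$, write $X_\Oc=X\otimes\Oc_K$ and
$$
\eta(X)=\frac1{2[K:\Qb]}\log\bigl[X_\Oc:(X_\Oc\cap W)\oplus(X_\Oc\cap\overline W)\bigr].
$$
Let $\mathbf H_0=\Oc_{E^\sharp}\mathbf H$, and let $A_x\to A_0$ be the corresponding isogeny. Since $f^d\Oc_{E^\sharp}$ preserves $\mathbf H$, every prime dividing its degree divides $f$. The index defining $\eta(\mathbf H)$ is a denominator for $\pi$. In the other direction, $\operatorname{disc}(E^\sharp)\pi$ preserves $\mathbf H_{0,\Oc}$, and $E^\sharp$ is a product of subfields of $K$. Writing $D_E$ for the absolute value of the discriminant, we get
\begin{equation}\label{eq:eta}
\log f\ll\eta(\mathbf H),\qquad \eta(\mathbf H_0)\ll\log D_E.
\end{equation}

\emph{Step 1: $\hF(A_0)\ge c_1\log D_E-O(1)$ for a constant $c_1>0$.}
The variety $A_0$ is a product of $g/2^{d-1}$ abelian varieties with CM by $\Oc_{E^\sharp}$ of the total reflex type. Each has height $\frac1{2d}\sum_\Phi\hF(E,\Phi)$, by \cite[\S9.3]{AGHM} (see also \cite[\S3.4]{How}). Let $\chi$ be the character of $E/F$, and put
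$$
\xi(s)=(D_E/D_F)^{s/2}\,\Gamma_{\mathbb R}(s+1)^d\,L(s,\chi)=\xi(1-s).
$$
The averaged Colmez formula \cite{AGHM,YZ} says that
$$
2^{-d}\sum_\Phi\hF(E,\Phi)=\tfrac12\,\xi'(1)/\xi(1)+O(1).
$$
For real $s\ge1$ we have $\xi'(s)/\xi(s)=\sum\operatorname{Re}\,(s-\beta-i\gamma)^{-1}$, the sum being over the zeros $\beta+i\gamma$ of $\xi$. Pairing $\beta$ with $1-\beta$ gives
$$
\frac{\xi'}\xi(1)\ge\frac12\sum\frac1{1+\gamma^2}\ge\frac14\,\frac{\xi'}\xi(2)=\frac18\log\frac{D_E}{D_F}+O(1).
$$
Since $D_F^2\le D_E$, the claim follows.

\emph{Step 2: $\hF(A_x)-\hF(A_0)=\eta(\mathbf H)-\eta(\mathbf H_0)+O(\log\log 3f)$.}
Put
$$
a=\log[\mathbf H_0:\mathbf H],\qquad
a_W=\frac{\log[\mathbf H_{0,\Oc}\cap W:\mathbf H_\Oc\cap W]}{[K:\Qb]}.
$$
Complex conjugation exchanges $W$ and $\overline W$, so $\eta(\mathbf H_0)-\eta(\mathbf H)=a/2-a_W$.

Let $a'$ be the logarithm of the order of the cokernel of $\omega_{A_x^\vee}\to\omega_{A_0^\vee}$ on invariant differentials, over a number field of good reduction, divided by the degree of that field. We apply Faltings' isogeny formula \cite[Lemma 5]{Fal} to the dual isogeny. Since $\hF$ is invariant under duality \cite{Ray}, this gives $\hF(A_0)-\hF(A_x)=a'-a/2$.

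For an abelian scheme $\mathcal A$ over $\Oc_{\Cb_p}$, Fargues proved that the cokernel of the Hodge--Tate map $T_p\mathcal A\otimes\Oc_{\Cb_p}\to\omega_{\mathcal A^\vee}$ is killed by $p^{1/(p-1)}$ for odd $p$, and by $4$ for $p=2$ \cite[Th\'eor\`eme II.1.1]{FGL}, \cite{Far}. We use this for $A_x$ and $A_0$ along each embedding $\overline\Qb\to\Cb_p$. The map commutes with $E^\sharp$, and $\pi$ kills its target. So its rational kernel is $W\otimes\Cb_p$, and its images are the projections of $\mathbf H$ and $\mathbf H_0$, tensored with $\Oc_{\Cb_p}$, to the quotient by $W$. Taking indices and averaging over the embeddings, we find
$$
a'=a-a_W+O\Bigl(\sum_{p\mid f}\frac{\log p}{p}\Bigr)=a-a_W+O(\log\log3f).
$$
This proves the claim.

\emph{Step 3: $\eta(\mathbf H)\ge\eta(\mathbf H_0)-O(1)$.}
Write $\eta=\sum_p\eta_p$, where $\eta_p$ is a function of the $\Zb_p$-lattice. It takes values in a discrete set of non-negative numbers, and it is invariant under $E^\sharp$-linear automorphisms. Intersecting with $W$ or $\overline W$ commutes with intersections of lattices, and $(X+X')_\Oc\cap W$ contains $X_\Oc\cap W+X'_\Oc\cap W$. Hence
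$$
\eta_p(X+X')+\eta_p(X\cap X')\le\eta_p(X)+\eta_p(X').
$$
So a sum of lattices minimizing $\eta_p$ is again a minimizer.

Put $R=\Oc_{E^\sharp}\otimes\Zb_p$. Adding the finitely many translates of a minimizer under $R^\times$, we get a minimizer stable under the span of $R^\times$. This span is $R$ for odd $p$, and it contains $2R$ for $p=2$. All $R$-stable lattices in $\mathbf H\otimes\Qb_p$ are isomorphic as $R$-modules. Thus $\mathbf H_0$ minimizes $\eta_p$ for odd $p$, and does so up to $O(1)$ for $p=2$.

\emph{Conclusion.} Let $0<\theta\le1$. The three steps give
$$
\hF(A_x)\ge c_1\log D_E+\theta\bigl(\eta(\mathbf H)-\eta(\mathbf H_0)\bigr)-O(\log\log3f)-O(1).
$$
Take $\theta$ to be a small constant. By \eqref{eq:eta}, we obtain $\hF(A_x)\ge c_2\log f-O(1)$ with $c_2>0$. Finally, $\hF(A_x)$ is bounded above by a linear function of an ample Weil height on $\Yb$ \cite[\S3]{Fal}. Lemma \ref{lem:weil} finishes the proof.
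\end{proof}

\subsection{Liouville inequalities}

From now on $m\ge2$, and the CM point $x$ is not on $\Zc(m,\mu)$. Enlarge $k\subset\Cb$ so that it contains $K$, the point $x$ lifts to $y\in Y(k)$, and all endomorphisms of $A_x$ are defined over $k$.

For a prime $\mathfrak p\mid p$ of $k$ with ramification index $e$, let $\Oc$ be the ring of integers of the completed maximal unramified extension of $k_{\mathfrak p}$. For positive $s\in\frac1e\Zb$, let $x_s$ be the reduction of $x$ modulo $\mathfrak p^{es}\Oc$. Let $R_{\mathfrak p}(s)$ be the cardinality of \eqref{eq:moduli} for $S=x_s$. As in \cite[\S7]{SSTT}, the moduli interpretation gives
\begin{equation}\label{eq:local}
i_p(x;m,\mu)=\log p\sum_{\mathfrak p\mid p}\frac{[k_{\mathfrak p}:\Qb_p]}{[k:\Qb]}\cdot\frac1e\sum_{s}R_{\mathfrak p}(s).
\end{equation}

\begin{prop}\label{prop:liouville}
\begin{enumerate}
\item Every complex conjugate $y'$ of $y$ satisfies $\rho(y')\ll h^+(x)+\log m$.
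\item If $R_{\mathfrak p}(s)\ne0$, then $s\log p\ll h^+(x)+\log m$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{prop:height}, it suffices to prove both bounds with $\log(fm)$ on the right.

(1) Since $f$ is Galois invariant, we may take $y'=y$. We may also assume $d(y,Z)\le1$. A nearest branch of $Z$ gives $\phi=\lambda+\nu\in L^\diamond_x$ with $Q(\lambda)=m$ and
$$
0<-q_{\tau_0}(\phi)\asymp m\,d(y,Z)^2 .
$$
The form $Q$ is positive definite on $z^\perp$, so $q_\tau(\phi)\ll m$ for every $\tau$. By \eqref{eq:q}, the numbers $gf^2q_\tau(\phi)$ are conjugate non-zero algebraic integers. Their product is at least $1$ in absolute value, so $d(y,Z)\gg(fm)^{-O(1)}$.

(2) Let $\phi$ lie in \eqref{eq:moduli} for $S=x_s$, and let $\overline A$ be the special fibre of $A_x$ over $\Oc$. Fix $\ell\ne p$. Let $V'\subset\End^0(\overline A)$ consist of the elements whose $\ell$-adic realization lies in $V^\diamond\otimes\Qb_\ell$. It contains $\phi$ and $N$. Its elements are Rosati-symmetric with scalar square, so $Q$ is positive definite on $V'$. It is stable under the rational operators $\phi'\mapsto\sum_\tau\tau(\alpha)\pi_\tau\phi'\pi_{\bar\tau}$ for $\alpha\in E$, and \eqref{eq:q} holds on it, as one checks $\ell$-adically. Therefore the numbers $gf^2q_\tau(\phi)$ are conjugate algebraic integers, and
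$$
0\le q_\tau(\phi)\le Q(\phi)=m+Q(\nu).
$$

Suppose first that they are non-zero. On the de Rham homology of $A_{x_s}$, the operator $f(1-\pi)$ maps into the Hodge filtration, $\phi$ preserves that filtration, and $f\pi$ kills it. So $(f\pi)\,\phi\,(f(1-\pi))\,\phi$ acts as zero. If $s\ge1$, crystalline functoriality lifts the action of $\End(A_{x_s})$ to $H_1^{\mathrm{dR}}(A_x/\Oc)$, with the usual traces \cite{BO}. Hence $gf^2q_{\tau_0}(\phi)$ has valuation at least $s$, where $p$ has valuation one. If $s<1$, the crystalline homology of $\overline A$ shows that its valuation is positive. In both cases its norm is a non-zero integer of size $(fm)^{O(1)}$ whose $p$-adic valuation is at least $\max(s,1)$. This gives the bound.

Suppose next that all $q_\tau(\phi)$ vanish. Then all $\phi_\tau$ vanish, so $\phi\in N\subset\End^0(A_x)$. We have $\phi\notin V(x)$, because $x$ is not on $\Zc(m,\mu)$. If $s\ge2$, then $\phi$ acts on $H_1^{\mathrm{dR}}(A_x/\Oc)$ and preserves the Hodge filtration, as a multiple of it does. By Grothendieck--Messing theory it would lift to $A_x$. So $s<2$.

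Moreover, $\phi$ is $\ell$-integral for every $\ell\neq p$, so it has order a non-trivial power of $p$ in $N/V(x)$. It pairs integrally with $V(x)\subset V(x_s)$. As $L_x^\diamond$ is unimodular, $V(x)^\vee$ is the image of $L_x^\diamond$ under the projection $v\mapsto v-\sum_\tau\pi_\tau v\pi_{\bar\tau}$. Thus $f^2$ kills $V(x)^\vee/V(x)$. It follows that $p\mid f$, and $s\log p\le2\log f$.
\end{proof}

\begin{rmk}\label{rmk:sharp}
If $E$ is imaginary quadratic, then $q_{\tau_0}(\phi)$ is rational. The proof shows that $x$ can meet $\Zc(m,\mu)$ only at primes $p\ll f^2m$. So one cannot take $c>1$ in Corollary \ref{cor:primes}.
\end{rmk}

\subsection{Counting special endomorphisms}

For a positive definite lattice $M$ with $Q(M)\subset\Zb$, let $\det M$ be the determinant of its bilinear form. Let $r(M,l)$ be the number of its vectors with $Q=l$.

\begin{lemma}\label{lem:count}
There is $\delta>0$ such that the following holds for all such $M$, all integers $l\ge1$ and all primes $p$. If $M$ has rank less than $n+2$, then $r(M,l)\ll l^{n/2-\delta}$. If $M$ has rank $n+2$ and $p^a\,\|\det M$, then
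$$
r(M,l)\ll l^{n/2}\min\bigl(p^{-a/2}+p^{-3/2},\ p^{-a/4}\bigr)+l^{n/2-\delta}.
$$
\end{lemma}

\begin{proof}
Let $r$ be the rank, and take a reduced basis with $1\le Q(v_1)\le\dots\le Q(v_r)$. The $i$th coordinate of a vector with $Q=l$ is $O((l/Q(v_i))^{1/2})$, so only basis vectors with $Q(v_i)\ll l$ occur. Fixing all coordinates but the first two leaves a definite equation in at most two variables, with coefficients of size $l^{O(1)}$. By the divisor bound it has $O_\epsilon(l^\epsilon)$ solutions. This proves the claim when $r<n+2$. Since $Q(v_r)\gg(\det M)^{1/r}$, it also gives a power saving over $l^{n/2}$ when $r=n+2$ and $\det M\ge l^\vartheta$, for any fixed $\vartheta>0$.

Now let $r=n+2$ and $\det M<l^\vartheta$. For $M'$ in the genus of $M$, identify the two discriminant forms and let $\Theta$ be the difference of the vector-valued theta series. Then $(\operatorname{Im}\tau)^{r/4}\|\Theta(\tau)\|$ is invariant under $\mathrm{SL}_2(\Zb)$. On the standard fundamental domain it is $\ll(\det M)^{O(1)}$, because the constant terms cancel and non-zero dual vectors have $Q\ge1/(2\det M)$. Hence
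$$
r(M,l)-r(M',l)\ll(\det M)^{O(1)}\,l^{r/4}.
$$
As $r/4<n/2$, this is a power saving over $l^{n/2}$ once $\vartheta$ is small.

By Siegel's formula, the weighted average of $r(M',l)$ over the genus is $\ll l^{n/2}\prod_\ell\beta_\ell$, where $\beta_\ell$ is $|\det M|_\ell^{1/2}$ times the local density. Let $\ell^{a_1},\dots,\ell^{a_r}$ be the elementary divisors of the Gram matrix at $\ell$. Expanding the density in Gauss sums gives
$$
\beta_\ell\le\sum_{j\ge0}\ell^{\,j-\frac12\sum_i\max(a_i,j)}.
$$
Since $r\ge5$, this is at most $1+O(\ell^{-3/2})$, so the product over $\ell\ne p$ is bounded. For $\ell=p$ we have $\sum_i\max(a_i,j)\ge\max(a,5j)$. The term $j=0$ is $p^{-a/2}$, and the $j$th term is at most both $p^{-3j/2}$ and $p^{-a/4-j/4}$. Summing over $j$ completes the proof.
\end{proof}

\begin{prop}\label{prop:count}
For all $\mathfrak p\mid p$ and all $s$,
$$
R_{\mathfrak p}(s)\ll m^{n/2}\min(p^{-1},p^{-s/4})+m^{n/2-\delta}.
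$$
\end{prop}

\begin{proof}
Put $D_L=|L^\vee/L|=\det\Lambda$ and $M=V(x_s)\cap\Lambda^\perp$. The map $\phi\mapsto D_L(\phi-\nu)$ shows that $R_{\mathfrak p}(s)\le r(M,D_L^2m)$. The rank of $M$ is at most $n+2$, and by Lemma \ref{lem:count} we may assume that equality holds.

Then $M\oplus\Lambda$ has rank $n^\diamond+2$, while its de Rham realization lies in a module of rank $n^\diamond+1$. So its determinant $D_L\det M$ vanishes modulo $\mathfrak p^{es}$. By the $\ell$-adic realization, this determinant is a square in $\Qb_\ell$ for every $\ell\ne p$. It is therefore a perfect square. With $p^a\,\|\det M$, we conclude that $a\ge\max(s,2)$ if $p\nmid D_L$, and that $a\ge s-O(1)$ for the finitely many other $p$. Now apply Lemma \ref{lem:count}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We compute the arithmetic degree of $x^*\Lc$ using the section $\sigma$, whose divisor on $\Mc$ is $\Zc(m,\mu)$. This gives
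$$
\sum_pi_p(x;m,\mu)=\frac{\widehat{\deg}\,x^*\Lc}{[k:\Qb]}+\bigl\langle\log\|\sigma\|\bigr\rangle .
$$
By Proposition \ref{prop:borcherds} and Lemma \ref{lem:weil}, the first term on the right is
$$
w\,h(x)+O\bigl(m^{\kappa/2}h^+(x)\bigr),
$$
and $m^{\kappa/2}=o(w)$. For the second term, fix $\epsilon>0$ and let $m$ be large enough for Proposition \ref{prop:green}. This condition does not involve $x$. We have $\langle b\rangle\ll h^+(x)$ by Lemma \ref{lem:weil}, and $\langle\rho\rangle\ll h^+(x)+\log m$ by Proposition \ref{prop:liouville}. Hence
$$
\bigl\langle\log\|\sigma\|\bigr\rangle=\tfrac12w\log m+O\bigl(\epsilon\,w\,(h^+(x)+\log m)\bigr).
$$
Since $h$ is bounded below, $h^+(x)+\log m\asymp h(x)+\frac12\log m$ for large $m$. This proves (1).

For (2), insert Proposition \ref{prop:count} into \eqref{eq:local}. By Proposition \ref{prop:liouville}, only values $s\le s_0$ occur, where $s_0\log p\ll h^+(x)+\log m$. The bound for $R_{\mathfrak p}(s)$ is non-increasing in $s$, so
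$$
\frac1e\sum_sR_{\mathfrak p}(s)\ll m^{n/2}\int_0^\infty\min(p^{-1},p^{-s/4})\,ds+s_0\,m^{n/2-\delta}
\ll\frac{m^{n/2}}p+s_0\,m^{n/2-\delta}.
$$
Multiplying by $\log p$ and averaging over $\mathfrak p\mid p$ gives (2). \qed

\begin{proof}[Proof of the corollaries]
A CM point lying on $\Zc(m,\mu)$ meets it in every characteristic. Let $x$ be any other CM point, and suppose that it meets $\Zc(m,\mu)$ in exactly $P$ characteristics. For large $m$, part (1) shows that $P\ge1$. The sum of $(\log p)/p$ over any $P$ primes is $O(\log 2P)$. So the two parts of the theorem give
$$
h^+(x)+\log m\ll\log 2P+P\,m^{-\delta}\bigl(h^+(x)+\log m\bigr).
$$
Therefore either $P\gg m^\delta$ or $\log2P\gg\log m$. This proves Corollary \ref{cor:primes}, and Corollary \ref{cor:unit} follows at once.

For Corollary \ref{cor:surfaces}, take $L=\Zb^5$ with $Q=x_0^2+x_1x_2+x_3x_4$. Outside a fixed finite set of primes containing $2$, the stack $\Mc$ is the moduli stack of principally polarized abelian surfaces. Let $\mu$ be the class with $Q(\mu)\equiv D/4$ modulo $\Zb$. The generic fibre of $\Zc(D/4,\mu)$ parametrizes surfaces with a Rosati-symmetric action of $\Oc_D$. The divisor is flat over $\Zb[1/2]$ \cite[\S4.5]{AGHM}, so each of its points in odd characteristic is a specialization of such a surface and inherits the action. Now apply Corollary \ref{cor:primes}, discard the finitely many excluded primes, and decrease $c$.
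\end{proof}

\begin{thebibliography}{99}

\bibitem{AGHM} F. Andreatta, E. Z. Goren, B. Howard, and K. Madapusi Pera, \emph{Faltings heights of abelian varieties with complex multiplication}, Ann. of Math. \textbf{187} (2018).

\bibitem{AMRT} A. Ash, D. Mumford, M. Rapoport, and Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge University Press, 2010.

\bibitem{BO} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology. I}, Invent. Math. \textbf{72} (1983).

\bibitem{BHK} Yu. Bilu, P. Habegger, and L. K\"uhne, \emph{No singular modulus is a unit}, Int. Math. Res. Not. (2020), no. 24.

\bibitem{Bor} R. E. Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. \textbf{97} (1999).

\bibitem{BMM} J.-B. Bost, J.-F. Mestre, and L. Moret-Bailly, \emph{Sur le calcul explicite des ``classes de Chern'' des surfaces arithm\'etiques de genre 2}, Ast\'erisque \textbf{183} (1990).

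\bibitem{BKY} J. H. Bruinier, S. S. Kudla, and T. Yang, \emph{Special values of Green functions at big CM points}, Int. Math. Res. Not. (2012), no. 9.

\bibitem{BK} J. H. Bruinier and U. K\"uhn, \emph{Integrals of automorphic Green's functions associated to Heegner divisors}, Int. Math. Res. Not. (2003), no. 31.

\bibitem{Cha} F. Charles, \emph{Exceptional isogenies between reductions of pairs of elliptic curves}, Duke Math. J. \textbf{167} (2018).

\bibitem{CU} L. Clozel and E. Ullmo, \emph{\'Equidistribution de sous-vari\'et\'es sp\'eciales}, Ann. of Math. \textbf{161} (2005).

\bibitem{Col98} P. Colmez, \emph{Sur la hauteur de Faltings des vari\'et\'es ab\'eliennes \`a multiplication complexe}, Compos. Math. \textbf{111} (1998).

\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem{Fal} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983).

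\bibitem{Far} L. Fargues, \emph{La filtration canonique des points de torsion des groupes $p$-divisibles}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{44} (2011).

\bibitem{FGL} L. Fargues, A. Genestier, and V. Lafforgue, \emph{L'isomorphisme entre les tours de Lubin--Tate et de Drinfeld}, Progr. Math. 262, Birkh\"auser, 2008.

\bibitem{GZ} B. H. Gross and D. B. Zagier, \emph{On singular moduli}, J. Reine Angew. Math. \textbf{355} (1985).

\bibitem{Hab} P. Habegger, \emph{Singular moduli that are algebraic units}, Algebra Number Theory \textbf{9} (2015).

\bibitem{HP} P. Habegger and F. Pazuki, \emph{Bad reduction of genus 2 curves with CM jacobian varieties}, Compos. Math. \textbf{153} (2017).

\bibitem{HMR} S. Herrero, R. Menares, and J. Rivera-Letelier, \emph{There are at most finitely many singular moduli that are $S$-units}, arXiv:2102.05041.

\bibitem{How} B. Howard, \emph{On the averaged Colmez conjecture}, arXiv:1811.00428.

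\bibitem{HM} B. Howard and K. Madapusi Pera, \emph{Arithmetic of Borcherds products}, Ast\'erisque \textbf{421} (2020).

\bibitem{JS} R. Jiang and A. N. Shankar, \emph{$S$-integrality for families of ordinary K3 surfaces and algebraicity theorems}, arXiv:2609.25703.

\bibitem{Kud} S. S. Kudla, \emph{Integrals of Borcherds forms}, Compos. Math. \textbf{137} (2003).

\bibitem{Li} Y. Li, \emph{Singular units and isogenies between CM elliptic curves}, Compos. Math. \textbf{157} (2021).

\bibitem{McG} W. J. McGraw, \emph{The rationality of vector valued modular forms associated with the Weil representation}, Math. Ann. \textbf{326} (2003).

\bibitem{MS} S. Mozes and N. Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems \textbf{15} (1995).

\bibitem{Mum} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. \textbf{42} (1977).

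\bibitem{PST} J. Pila, A. N. Shankar, and J. Tsimerman, \emph{Canonical heights on Shimura varieties and the Andr\'e--Oort conjecture}, with an appendix by H. Esnault and M. Groechenig, arXiv:2109.08788.

\bibitem{Ray} M. Raynaud, \emph{Hauteurs et isog\'enies}, Ast\'erisque \textbf{127} (1985).

\bibitem{Rem} G. R\'emond, \emph{Propri\'et\'es de la hauteur de Faltings}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (2022).

\bibitem{Sch} J. Schofer, \emph{Borcherds forms and generalizations of singular moduli}, J. Reine Angew. Math. \textbf{629} (2009).

\bibitem{SSTT} A. N. Shankar, A. Shankar, Y. Tang, and S. Tayou, \emph{Exceptional jumps of Picard ranks of reductions of K3 surfaces over number fields}, Forum Math. Pi \textbf{10} (2022).

\bibitem{TT} S. Tayou and N. Tholozan, \emph{Equidistribution of Hodge loci II}, arXiv:2103.15717.

\bibitem{YZ} X. Yuan and S.-W. Zhang, \emph{On the averaged Colmez conjecture}, Ann. of Math. \textbf{187} (2018).

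\bibitem{Zar} Yu. G. Zarhin, \emph{Hodge groups of K3 surfaces}, J. Reine Angew. Math. \textbf{341} (1983).

\end{thebibliography}
\end{document}
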